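# Vortex Tubes Obstruct Homogenization: The Curvature $G$-Equation in ABC Flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao, Long, Xin, and Yu, and then Mitake, Mooney, Tran, Xin, and Yu, asked whether the curvature $G$-equation has an effective burning velocity at every intensity in the Arnold–Beltrami–Childress (ABC) flow. We show that it does not. For the 1:1:1 flow, for an open set of ABC parameters of full measure, and for every positive Markstein length, two open parts of the periodic cell burn at different linear rates once the intensity is large. The rescaled solutions then have no subsequence converging in $L^1_{\rm loc}$. The failure holds on an open cone of directions and survives $C^4$-small smooth incompressible perturbations of the flow.

The proof carries the two opposite comparisons used by Caprio for the strain equation over to a second order equation, with a thin KAM tube as the trap. We prove that every ABC flow with positive parameters has a unique fastest periodic orbit in one coordinate direction, and we verify its twist condition in the 1:1:1 case by hand. This also gives the vortex tubes and the linear speed-up of KPP fronts that Xin, Yu, and Zlatoš left open for that flow.

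## 1. Introduction

In the level set description of a premixed flame, the burned gas at time $t$ fills $\{G(\cdot,t)<0\}$. The front is carried by the surrounding gas, whose velocity we write as $AV$, where $A>0$ is the *intensity*. It also advances by burning.

A front that bulges into cold gas burns more slowly than a flat one. Markstein's law models this by the burning speed $(1-d\kappa)_+$. Here $d>0$ is the *Markstein length* and $\kappa$ is the sum of the principal curvatures, positive for a convex burned region. The positive part keeps burned gas from turning back into fuel. A flat initial front with normal $p$ then evolves by the *curvature $G$-equation*

$$
G_t+\Big(1-d\operatorname{div}\frac{DG}{|DG|}\Big)_+|DG|+AV(X)\cdot DG=0,\qquad G(X,0)=p\cdot X. \tag{1.1}
$$

Throughout, $V$ is smooth and divergence free on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. An *effective burning velocity* exists in the direction $p$ if $-G(X,t)/t$ converges, as $t\to\infty$, to a number independent of $X$.

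Such a velocity exists at every intensity in the planar cellular flow [GLXY]. It ceases to exist in strong three dimensional shear flows [MMTXY]. The streamlines of a shear flow are straight, so one may hope that a flow with swirls and chaotic streamlines stirs the flame well enough to restore a single speed. The standard test case is the ABC flow

$$
V_{abc}(X)=(a\sin x_3+c\cos x_2,\ b\sin x_1+a\cos x_3,\ c\sin x_2+b\cos x_1),\qquad a,b,c>0 .
$$

Whether it has an effective burning velocity for all $A$ is Question 3 of [GLXY] and Question 2 of [MMTXY]. The latter also asks whether the failure seen in shear flows is generic.

We answer the ABC question in the negative, for $V_{111}$ and for almost every $(a,b,c)$. We also show that the failure occurs on a nonempty open set of incompressible flows.

### 1.1. Organization

Section 2 contains the statements and an outline, and Section 3 describes earlier work. Sections 4 and 5 prove a criterion valid for general flows. Sections 6–8 verify it for ABC flows, and Section 9 derives the corollaries. The classical results that we quote are stated in Appendix A.

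## 2. Main Theorems: Overview

Subsets of $\mathbb T^3$ are identified with their periodic lifts.

**Theorem 2.1 (Two Burning Rates in ABC Flows).** *There is an open set $\mathcal O\subset(0,\infty)^3$ of full Lebesgue measure, containing $(1,1,1)$, with the following property. For each $(a,b,c)\in\mathcal O$ there are a $C^4$-neighborhood $\mathcal N$ of $V_{abc}$ among smooth divergence free fields and a nonempty open cone $\mathcal C\subset\mathbb R^3$ such that the following holds.*

*For all $V\in\mathcal N$, $p\in\mathcal C$, and $d>0$, there are nonempty open sets $U_{\rm f},U_{\rm s}\subset\mathbb T^3$ and constants $\sigma_{\rm f}>\sigma_{\rm s}$, $A_0$, $C$ for which the solution of (1.1) satisfies*

$$
\begin{aligned}
G(X,t)&\le p\cdot X-\sigma_{\rm f}At+C, && X\in U_{\rm f},\\
G(X,t)&\ge p\cdot X-\sigma_{\rm s}At-C, && X\in U_{\rm s},
\end{aligned} \tag{2.1}
$$

*for all $A\ge A_0$ and $t\ge0$. In particular, there is no effective burning velocity in the direction $p$ for any $A\ge A_0$. For $(a,b,c)=(1,1,1)$, one can take $e_1\in\mathcal C$.*

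**Corollary 2.2 (No Strong Small Scale Limit).** *In the setting of Theorem 2.1, let $A\ge A_0$, and let $G^\varepsilon$ solve (1.1) with $V(X/\varepsilon)$ and $\varepsilon d$ in place of $V$ and $d$. Then no sequence $G^{\varepsilon_j}$ with $\varepsilon_j\downarrow0$ converges in $L^1_{\rm loc}(\mathbb R^3\times(0,\infty))$.*

Theorem 2.1 rests on two properties of a single streamline.

**Definition 2.3 (Calibrated Orbits and Twist Orbits).** Let $\Gamma\subset\mathbb T^3$ be a nonconstant periodic orbit of $V$.

1. $\Gamma$ is *calibrated in the direction $p$* if there are $\sigma\in\mathbb R$ and $\phi\in C^2(\mathbb R^3)$, with $\phi-p\cdot X$ periodic, such that $V\cdot D\phi\le\sigma$, with equality exactly on $\Gamma$.
2. $\Gamma$ is a *twist orbit* if its Poincaré map has multipliers $\lambda,\bar\lambda$ on the unit circle, with $\lambda^k\ne1$ for $1\le k\le4$, and has a nonzero first Birkhoff coefficient (Appendix A.2).

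Integrating $V\cdot D\phi$ along streamlines shows that a calibrated orbit has mean speed $\sigma$ in the direction $p$. No streamline is faster, and every other periodic orbit is strictly slower. In particular, each direction has at most one calibrated orbit.

**Theorem 2.4 (Trapping Criterion).** *If a smooth divergence free field $V$ has a twist orbit calibrated in the direction $p$, then for every $d>0$ the conclusion (2.1) holds for all large $A$.*

**Theorem 2.5 (The Fastest ABC Orbit).** *If $0<b\le\min\{a,c\}$, then $V_{abc}$ has a periodic orbit calibrated in the direction $e_1$. It is a twist orbit when $a=b=c$, and for almost every such $(a,b,c)$.*

A cyclic permutation of the coordinates permutes $a,b,c$ cyclically, so the assumption that $b$ is smallest loses no generality.

**Corollary 2.6 (Vortex Tubes and KPP Fronts).** *The flow $V_{111}$ has invariant solid tori whose lifts run along each of the three coordinate axes. For every KPP nonlinearity $f$ and unit vector $p$, the minimal front speed $c^*(p,A)$ of $u_t+AV_{111}\cdot Du=\Delta u+f(u)$ satisfies $\lim_{A\to\infty}c^*(p,A)/A>0$.*

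### 2.1. The Proof of Theorem 2.1 in Four Moves

*1. Drop the Burning Term.* Burning speeds are nonnegative, so the flame is at least as fast as pure transport. This gives the fast estimate on any thin invariant neighborhood of the fastest orbit.

*2. Switch Off Burning on an Invariant Surface.* If an invariant tube has mean curvature above $1/d$, neither burning nor transport crosses its wall. A logarithmic barrier turns this into a lower bound for $G$ outside the tube. The burning term of the barrier is bounded independently of $A$.

*3. Make the Exterior Slower.* A calibration shows that transport outside the tube is slower by an amount proportional to $A$. For large $A$, burning cannot make up the difference. We construct the calibration as an affine function of two sines, which reduces a global inequality to a bound on a $2\times2$ matrix.

*4. Produce the Tube.* Moser's theorem surrounds a twist orbit by thin invariant tubes with nearly elliptical cross sections. We verify the twist condition at $(1,1,1)$, and analyticity extends it to almost all parameters.

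## 3. Related Literature

### 3.1. Effective Burning Velocities

For $d=0$, homogenization in periodic incompressible flows was proved in [CNS, XY]; see [XYR] for a survey. The closest result to ours is that of Mitake, Mooney, Tran, Xin, and Yu [MMTXY]. For shear flows they reduce (1.1) to an equation of minimal surface type, and the obstruction comes from large curvature around the fastest straight streamline. That mechanism is theirs. For an ABC flow no such reduction is available, and both the fastest streamline and the invariant tubes around it have to be found. Caffarelli and Monneau [CM] gave an earlier three dimensional counterexample for forced mean curvature flow without drift.

### 3.2. Opposite Comparisons and the Cutoff

We take the plan of the proof from Caprio [C], who treats the first order strain equation in a planar cellular flow. There, a smaller Hamiltonian supplies a fast point. A larger one, whose transverse coefficient vanishes on an invariant segment because of the cutoff, supplies a slow point. In (1.1) the cutoff depends on the Hessian of the solution, so our upper comparison is made only along a specially chosen barrier. The exterior of an invariant torus takes the place of the segment.

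### 3.3. Orbits of the ABC Flow

Vortex tubes were observed numerically in [DFGHMS]. Spiral orbits near the integrable case were constructed in [MXYZ], and elliptic and hyperbolic orbits in other perturbative regimes in [SL]. Computer assisted proofs of periodic orbits appear in [BL].

Xin, Yu, and Zlatoš [XYZ] proved that $V_{111}$ has an unbounded orbit that is periodic on the torus, and we use their reflection argument. They left open the existence of vortex tubes and the linear growth of KPP speeds. Kao, Liu, and Xin [KLX] found numerically that the fastest orbit of $V_{111}$ is periodic, with speed about $1.942$.

Calibrations are a standard device of Aubry–Mather theory and ergodic optimization [Ma]. Far from integrability, twist conditions are often verified by computer [KS]. Here all estimates can be checked by hand, and decimals are rounded in the safe direction.

## 4. Setting and the Two Comparisons

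Let $\Phi_t$ be the flow of $V$. Equation (1.1) reads $G_t+B(D^2G,DG)+AV\cdot DG=0$, where

$$
B(M,q)=\Big(|q|-d\operatorname{tr}\Big[\Big(I-\frac{q\otimes q}{|q|^2}\Big)M\Big]\Big)_+ .
$$

We write $B^*$ for its upper semicontinuous envelope, which is locally bounded.

### 4.1. The Fast Comparison

**Lemma 4.1 (Transport Bound).** *One has $G(X,t)\le p\cdot\Phi_{-At}(X)$.*

*Proof.* Since $B\ge0$, the periodic function $G-p\cdot X$ is a subsolution of $v_t+AV\cdot(p+Dv)=0$ with zero initial value. Compare it with the smooth periodic solution $p\cdot(\Phi_{-At}(X)-X)$. ∎

### 4.2. The Slow Comparison

An *invariant tube* is an open solid torus in $\mathbb T^3$ that is invariant under $\Phi_t$ and has an embedded $C^2$ boundary.

**Proposition 4.2 (Exterior Barrier).** *Let $\mathcal T$ be an invariant tube whose boundary has mean curvature greater than $1/d$, and let $\Omega=\mathbb T^3\setminus\overline{\mathcal T}$. Suppose that $\phi-p\cdot X$ is periodic and $C^2$, and that $V\cdot D\phi\le s$ on $\Omega$. For each $\eta>0$ there are $g\in C(\Omega)$ and $C_0>0$, both independent of $A$, such that*

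$$
G(X,t)\ge p\cdot X+g(X)-\big((s+\eta)A+C_0\big)t,\qquad X\in\Omega,\ t\ge0 .
$$

*Proof.* Choose $\rho\in C^2(\mathbb T^3)$, positive on $\Omega$ and negative on $\mathcal T$, with $D\rho\ne0$ on $\partial\mathcal T$. The $C^1$ function $V\cdot D\rho$ vanishes on $\partial\mathcal T$. Hence $|V\cdot D\rho|\le L\rho$ on $\Omega$ for some $L>0$. Put $\delta=\eta/L$ and

$$
\Psi=\phi+\delta\log\rho-C_1,
$$

where $C_1$ is so large that $g:=\Psi-p\cdot X\le0$. Then $V\cdot D\Psi\le s+\eta$ on $\Omega$.

The gradient $D\Psi$ is a positive multiple of $N=D\rho+\delta^{-1}\rho\,D\phi$. This field is $C^1$ and nonzero near $\partial\mathcal T$, and

$$
\operatorname{div}\frac N{|N|}=\frac1{|N|}\operatorname{tr}\Big[\Big(I-\frac{N\otimes N}{|N|^2}\Big)\big(D^2\rho+\delta^{-1}D\phi\otimes D\rho+\delta^{-1}\rho D^2\phi\big)\Big].
$$

On $\partial\mathcal T$ we have $N=D\rho$ and $\rho=0$, so the last two matrices contribute nothing. There the expression equals the mean curvature of $\partial\mathcal T$. By continuity it exceeds $1/d$ nearby, and so $B(D^2\Psi,D\Psi)=0$ on $\{0<\rho<\rho_0\}$ for some $\rho_0>0$. Therefore

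$$
C_0:=1+\sup_\Omega B^*(D^2\Psi,D\Psi)<\infty .
$$

The function $W=G-\Psi+((s+\eta)A+C_0)t$ is periodic in $X$ and nonnegative at $t=0$. It tends to $+\infty$ at $\partial\Omega$, locally uniformly in $t$. Suppose that $W$ is negative somewhere. Then, for suitable $T,\epsilon>0$, the function $W+\epsilon/(T-t)$ attains a negative minimum in $\Omega\times(0,T)$. The supersolution inequality for $G$ at that point gives

$$
0\le-(s+\eta)A-C_0+B^*(D^2\Psi,D\Psi)+AV\cdot D\Psi\le-1,
$$

a contradiction. ∎

## 5. Thin Invariant Tubes

**Proposition 5.1 (Tubes of Large Curvature).** *Every neighborhood of a twist orbit $\Gamma$ contains invariant tubes around $\Gamma$ whose boundaries have arbitrarily large minimum mean curvature.*

*Proof.* Parametrize a transversal disc by $\iota(\zeta)$, where $\zeta\in\mathbb C$ is the normal form coordinate of Appendix A.2. The Poincaré map is $\zeta\mapsto\lambda\zeta e^{i\tau|\zeta|^2}+O(|\zeta|^4)$ with $\tau\neq0$. Substituting $\zeta=r\sqrt R\,e^{i\varphi}$, with $1\le R\le2$ and $r$ small, gives

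$$
(\varphi,R)\mapsto\big(\varphi+\arg\lambda+\tau r^2R+O(r^3),\ R+O(r^3)\big),
$$

where the errors are $O(r^3)$ in every $C^l$ norm. The map preserves the flux of $V$ through the disc, so each simple closed curve around the fixed point meets its image. By Theorem A.1, for any $\epsilon>0$ and all small $r$, there is an invariant curve $r\mathbf r(\varphi)$, where $\mathbf r$ is within $\epsilon$ in $C^2$ of a circle of radius in $[1,\sqrt2]$.

The disc bounded by this curve is invariant, and the streamlines through it form an invariant tube. Its boundary is covered by the local parametrizations

$$
X(\varphi,t)=\Phi_t\big(\iota(r\mathbf r(\varphi))\big)=\Gamma(t)+rJ_t\mathbf r(\varphi)+O(r^2)\quad\text{in }C^2,
$$

where $t$ ranges over a fixed compact interval and $J_t=D(\Phi_t\circ\iota)(0)$.

Let $\mathbf k_t(\varphi)$ be the orthogonal projection of $J_t\mathbf r(\varphi)$ onto $V(\Gamma(t))^\perp$. The range of $J_t$ is transversal to $V(\Gamma(t))$. Thus $\mathbf k_t$ is $C^2$-close to an ellipse from a fixed compact family. Once $\epsilon$ is fixed small enough, the curvature of $\mathbf k_t$ is at least some $k_0>0$ independent of $t$ and $r$.

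The outward normal $\mathbf n$ of the tube differs by $O(r)$ from the outward normal $\mathbf n_0$ of the plane curve $\mathbf k_t$. Since $X_\varphi$, $X_{\varphi t}$, and $X_{\varphi\varphi}$ are $O(r)$, the mean curvature equals

$$
-\frac{\big(|X_t|^2X_{\varphi\varphi}-2(X_t\cdot X_\varphi)X_{\varphi t}+|X_\varphi|^2X_{tt}\big)\cdot\mathbf n}{|X_t\times X_\varphi|^2}
=-\frac{\mathbf k_t''\cdot\mathbf n_0}{r|\mathbf k_t'|^2}+O(1)\ge\frac{k_0}r-O(1).
$$

Now let $r\to0$. ∎

*Proof of Theorem 2.4.* Let $\phi$ and $\sigma$ calibrate $\Gamma$. Take a thin tube $\mathcal T\supset\Gamma$ with mean curvature greater than $1/d$, and set

$$
s=\max_{\mathbb T^3\setminus\mathcal T}V\cdot D\phi<\sigma,\qquad \eta=\frac{\sigma-s}4 .
$$

Let $U_{\rm f}$ be a thinner invariant tube on which $V\cdot D\phi\ge\sigma-\eta$. On it, $\phi(\Phi_{-At}X)\le\phi(X)-(\sigma-\eta)At$. As $\phi-p\cdot X$ is bounded, Lemma 4.1 gives the first line of (2.1) with $\sigma_{\rm f}=\sigma-\eta$.

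Let $U_{\rm s}$ be any nonempty open set with closure in $\mathbb T^3\setminus\overline{\mathcal T}$. For $A\ge A_0:=C_0/\eta$, Proposition 4.2 gives the second line with $\sigma_{\rm s}=s+2\eta=\sigma-2\eta$. ∎

## 6. The Fastest Orbit of the ABC Flow

Assume that $0<b\le\min\{a,c\}$. Divide the field by $a+c$, and put $(x,y,z)=(x_1,x_2,x_3-\pi/2)$ and $(\alpha,\beta,\gamma)=(c,a,b)/(a+c)$. The streamlines of the resulting field $V$ solve

$$
\dot x=F:=\alpha\cos y+\beta\cos z,\qquad \dot y=\gamma\sin x-\beta\sin z,\qquad \dot z=\gamma\cos x+\alpha\sin y, \tag{6.1}
$$

with $\alpha+\beta=1$ and $0<\gamma\le\min\{\alpha,\beta\}$. Where $F>0$ we use $x$ as the independent variable and write $'=d/dx$.

Set $u=\frac32\alpha\beta\le\frac38$. Since $\alpha^3\beta^2$ and $\alpha^2\beta^3$ are at most $108/3125$,

$$
\max\{\alpha,\beta\}\,u^2\le0.0778. \tag{6.2}
$$

Suppose that $|y|,|z|<\pi/2$, $|\sin y|\le u|\cos x|$, and $|\sin z|\le u|\sin x|$. With $c_0=\sqrt{1-u^2}$, we then have

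$$
\cos y,\ \cos z\ge c_0\ge0.927,\qquad \frac{1-c_0}{c_0}\le0.56\,u^2,\qquad F\ge1-\frac{0.0778}{1+c_0}\ge0.959 . \tag{6.3}
$$

### 6.1. Construction of the Orbit

**Lemma 6.1 (A Symmetric Orbit).** *System (6.1) has an orbit $\Gamma=\{(x,y_0(x),z_0(x))\}$ such that $|y_0|,|z_0|<\pi/2$, $y_0$ is even, $z_0$ is odd, both change sign under $x\mapsto x+\pi$, and*

$$
\sin y_0=-U\cos x,\quad \sin z_0=W\sin x,\quad 0\le U,W\le u,\quad |\dot y_0|\le u|\sin x|,\quad|\dot z_0|\le u|\cos x| . \tag{6.4}
$$

*Proof.* Define

$$
U_*=\frac{\gamma\alpha}{1-\alpha\beta},\qquad W_*=\frac{\gamma\beta}{1-\alpha\beta},\qquad e=\frac{\beta U_*}4=\frac{\alpha W_*}4 .
$$

Then $\gamma-\beta W_*=U_*$ and $\gamma-\alpha U_*=W_*$. The intervals $I_1=[U_*-e,U_*+e]$ and $I_2=[W_*-e,W_*+e]$ lie in $[0,u]$, because their right endpoints are at most $\frac98\alpha\beta/(1-\alpha\beta)\le u$.

Consider the closed convex set of continuous pairs $(Y,Z)=(\sin y,\sin z)$ on $[0,\pi/2]$ of the form $(-U\cos x,W\sin x)$, with $U(x)\in I_1$ and $W(x)\in I_2$. Send such a pair to

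$$
\Big(-\int_x^{\pi/2}\frac{\cos y}F(\gamma-\beta W)\sin s\,ds,\ \ \int_0^x\frac{\cos z}F(\gamma-\alpha U)\cos s\,ds\Big).
$$

The number $\gamma-\beta W$ is within $\beta e$ of $U_*$, so it lies in $I_1\subset[0,\frac54U_*]$. By (6.3),

$$
\Big|\frac{\cos y}F-1\Big|=\frac{\beta|\cos y-\cos z|}F\le0.56\,\beta u^2 .
$$

Multiplication by $\cos y/F$ therefore moves $\gamma-\beta W$ by at most $0.7\beta u^2U_*=6.3\,\alpha^2\beta^2e\le\alpha e$, where we used $\alpha\beta^2\le4/27$. Thus $\frac{\cos y}F(\gamma-\beta W)\in I_1$. In the same way, $\frac{\cos z}F(\gamma-\alpha U)\in I_2$.

So the map preserves the set. It is continuous and compact, and Schauder's theorem gives a fixed point. This is a solution on $[0,\pi/2]$ that satisfies (6.4) and $z_0(0)=y_0(\pi/2)=0$. Extend it by the reversing symmetries $(x,y,z)\mapsto(-x,y,-z)$ and $(x,y,z)\mapsto(\pi-x,-y,z)$. ∎

### 6.2. A Global Calibration

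**Proposition 6.2 (Calibration).** *Let $\Gamma$ be any orbit as in Lemma 6.1. There is a smooth function*

$$
S=\ell_0(x)+\alpha\ell_1(x)\sin y+\beta\ell_2(x)\sin z,
$$

*with $\ell_0',\ell_1,\ell_2$ of period $2\pi$, such that $V\cdot DS=1$ on $\Gamma$ and*

$$
V\cdot DS\le1-0.02\big[\alpha(1-\cos(y-y_0))+\beta(1-\cos(z-z_0))\big]\quad\text{on }\mathbb T^3. \tag{6.5}
$$

*If $T$ is the period of $\Gamma$, then $\phi=2\pi S/T$ calibrates $\Gamma$ in the direction $e_1$.*

*Proof. Step 1: the adjoint equation.* Write $F_0$ for $F$ along $\Gamma$. Given $\ell_1,\ell_2$, put

$$
\Delta=\ell_1\dot y_0-\ell_2\dot z_0,\qquad n_1=\frac{1+\beta\Delta\cos z_0}{F_0\cos y_0},\qquad n_2=\frac{1-\alpha\Delta\cos y_0}{F_0\cos z_0}.
$$

Then

$$
n_1\cos y_0-n_2\cos z_0=\Delta,\qquad \alpha n_1\cos^2y_0+\beta n_2\cos^2z_0=1. \tag{6.6}
$$

We solve, on $[0,\pi/2]$,

$$
F_0\ell_1'=n_1\sin y_0-\beta\ell_2\cos z_0,\qquad F_0\ell_2'=n_2\sin z_0+\alpha\ell_1\cos y_0,\qquad \ell_1(0)=\ell_2(\tfrac\pi2)=0. \tag{6.7}
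$$

Let $k=1.9u$, $\theta_1=\max(\alpha\cos y_0/F_0)$, and $\theta_2=\max(\beta\cos z_0/F_0)$. Then $\theta_i\le1$, and $\theta_1\theta_2\le0.272$ by (6.3). Consider the continuous pairs

$$
\ell_1=-L_1\sin x,\quad \ell_2=-L_2\cos x,\qquad -\theta_2k\le L_1\le k,\quad -\theta_1k\le L_2\le k .
$$

For these, $|\Delta|\le ku$, so $\max\{\alpha,\beta\}|\Delta|\le0.148$ by (6.2). Hence

$$
n_i\ge0.852,\qquad \frac{n_i}{F_0}\le\frac{1.148}{0.959^2\cdot0.927}\le1.35 .
$$

The values that (6.7) prescribes for $-\ell_1'/\cos x$ and $\ell_2'/\sin x$ are

$$
\frac{n_1U}{F_0}-\frac{\beta\cos z_0}{F_0}L_2\qquad\text{and}\qquad\frac{n_2W}{F_0}-\frac{\alpha\cos y_0}{F_0}L_1 .
$$

They are at least $-\theta_2k$ and $-\theta_1k$, respectively. Both are at most $1.35u+0.272k\le k$. Thus the integrated form of (6.7) preserves our set, and Schauder's theorem gives a solution with

$$
|\ell_1|,|\ell_2'|\le k|\sin x|,\qquad|\ell_2|,|\ell_1'|\le k|\cos x|. \tag{6.8}
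$$

Extend $\ell_1$ with the reflection symmetries of $\sin x$, and $\ell_2$ with those of $\cos x$. The equations are invariant under these reflections, so we obtain a smooth periodic solution with the same bounds.

*Step 2: a quadratic identity.* Direct differentiation gives $V\cdot DS=\alpha P_1\cos y+\beta P_2\cos z$, where

$$
P_1=\partial_xS+\ell_1(\gamma\sin x-\beta\sin z),\qquad P_2=\partial_xS+\ell_2(\gamma\cos x+\alpha\sin y).
$$

Choose $\ell_0'$ so that $P_1=n_1\cos y_0$ on $\Gamma$. By (6.6), we then have $P_2=n_2\cos z_0$ and $V\cdot DS=1$ on $\Gamma$.

Fix $x$ and set $\mathbf c=(\sqrt\alpha\cos y,\sqrt\beta\cos z)$ and $\mathbf s=(\sqrt\alpha\sin y,\sqrt\beta\sin z)$. Then $V\cdot DS=\mathbf c\cdot(\mathbf v+M\mathbf s)$, where $\mathbf v$ depends only on $x$ and

$$
M=\begin{pmatrix}\alpha\ell_1'&\sqrt{\alpha\beta}\,(\ell_2'-\ell_1)\\ \sqrt{\alpha\beta}\,(\ell_1'+\ell_2)&\beta\ell_2'\end{pmatrix}.
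$$

Let $\mathbf c_0,\mathbf s_0$ be the values on $\Gamma$, and let $N=\operatorname{diag}(n_1,n_2)$. The choice of $\ell_0'$ says that $\mathbf v+M\mathbf s_0=N\mathbf c_0$. The equations (6.7) say that $M^{\mathsf T}\mathbf c_0=N\mathbf s_0$. With $\hat{\mathbf c}=\mathbf c-\mathbf c_0$ and $\hat{\mathbf s}=\mathbf s-\mathbf s_0$, it follows that

$$
V\cdot DS-1=\hat{\mathbf c}\cdot N\mathbf c_0+\hat{\mathbf s}\cdot N\mathbf s_0+\hat{\mathbf c}\cdot M\hat{\mathbf s}
=-\frac12\sum_{i=1}^2n_i(\hat{\mathbf c}_i^2+\hat{\mathbf s}_i^2)+\hat{\mathbf c}\cdot M\hat{\mathbf s}.
$$

The last equality holds because each $\mathbf c_i^2+\mathbf s_i^2$ is constant.

By (6.8), the squared Frobenius norm of $M$ is at most

$$
k^2\big[(\alpha^2+4\alpha\beta)\cos^2x+(\beta^2+4\alpha\beta)\sin^2x\big]\le\tfrac43k^2\le0.823^2 .
$$

Hence $V\cdot DS-1\le-\frac12(0.852-0.823)(|\hat{\mathbf c}|^2+|\hat{\mathbf s}|^2)$, which implies (6.5).

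Finally, integrating $V\cdot DS=1$ along $\Gamma$ gives $\ell_0(x+2\pi)-\ell_0(x)=T$. So $\phi-x$ is periodic. ∎

In particular, the orbit in Lemma 6.1 is unique.

### 6.3. Ellipticity

Let $\mathcal P$ be the Poincaré map of $\Gamma$ on $\{x=0\}$. Let $\mathcal Q$ be the passage map from $x=0$ to $x=\pi$, followed by $(y,z)\mapsto(-y,-z)$. System (6.1) is invariant under $(x,y,z)\mapsto(x+\pi,-y,-z)$, so $\mathcal P=\mathcal Q^2$. The map $\mathcal Q$ fixes $(y_0(0),z_0(0))$ and preserves $F\,dy\wedge dz$.

**Lemma 6.3 (Nonreal Multipliers).** *The multipliers of $\mathcal Q$ at this fixed point are nonreal and have modulus one.*

*Proof.* For a solution $(\delta y,\delta z)$ of the variational equation in $x$, put $\xi=(\sqrt\alpha\,\delta y,\sqrt\beta\,\delta z)$ and $\omega=\sqrt{\alpha\beta}\le\frac12$. Then

$$
F_0\,\xi'=\omega\,(-\xi_2\cos z_0,\ \xi_1\cos y_0)+(\mathbf s_0\cdot\xi)\,(\sqrt\alpha\,y_0',\ \sqrt\beta\,z_0').
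$$

By (6.4), the last term has norm at most $u^2|\xi|/F_0\le0.3\,\omega|\xi|$. The angular velocity of a nonzero solution therefore lies between $0.6\,\omega>0$ and $1.3\,\omega/0.959<1$. Over $[0,\pi]$ it turns by an angle in $(0,\pi)$. So $D\mathcal Q$ has no real eigenvector. Its determinant is one. ∎

## 7. The Twist Condition for the 1:1:1 Flow

**Proposition 7.1 (Nonzero Twist).** *If $\alpha=\beta=\gamma=\frac12$, then $\Gamma$ is a twist orbit.*

The proof occupies this section.

### 7.1. Canonical Coordinates and the Location of the Orbit

Set

$$
\theta=x+\frac\pi4,\qquad q_1=\sin\frac{y+z}2,\qquad q_2=\sin\frac{y-z}2,\qquad c_i=\sqrt{1-q_i^2}.
$$

Near $\Gamma$ we have $F=c_1c_2$, and (6.1) becomes

$$
q_1'=\frac{2^{-1/2}\sin\theta+q_2c_1}{2c_2}=\frac12K_2,\qquad q_2'=-\frac{2^{-1/2}\cos\theta+q_1c_2}{2c_1}=-\frac12K_1. \tag{7.1}
$$

Here subscripts on $K$ denote derivatives in $q$, and

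$$
K(\theta,q)=-c_1c_2+2^{-1/2}(\cos\theta\,\arcsin q_1+\sin\theta\,\arcsin q_2).
$$

The reversing symmetry $(\theta,q_1,q_2)\mapsto(-\theta,q_1,-q_2)$ preserves $F$. It sends $\Gamma$ to a periodic orbit with the same mean speed, hence to $\Gamma$ itself. So along $\Gamma$, $q_1$ is even, $q_2$ is odd, and both change sign under $\theta\mapsto\theta+\pi$. We may therefore write

$$
q_1=-R_1(\theta)\cos\theta,\qquad q_2=-R_2(\theta)\sin\theta,
$$

with $R_i$ continuous, even, and $\pi$-periodic.

Let $E=\max_{i,\theta}|R_i-0.239|$. Integrating (7.1) from $\theta\in[0,\pi/2)$ to $\pi/2$ shows that $R_1(\theta)$ is a weighted average of

$$
\frac{2^{-1/2}-R_2c_1}{2c_2}=0.239+\frac{2^{-1/2}-0.239(c_1+2c_2)-(R_2-0.239)c_1}{2c_2}.
$$

Since $c_1c_2\ge0.959$ and $(2c_2-1)(1-c_1)\ge0$, we have $2.918\le c_1+2c_2\le3$. The last fraction is thus at most $(0.01+E)/1.918$ in absolute value. The same holds for $R_2$, by integration from $0$. Hence $E\le0.01/0.918<0.011$, and

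$$
0.228\le R_1,R_2\le0.25. \tag{7.2}
$$

### 7.2. Derivatives Along the Orbit

Put $s_i=q_i^2$ and $k_i=2^{-1/2}/R_i$. By (7.2),

$$
0.0519\le s_1+s_2\le\tfrac1{16},\qquad 2.828\le k_i\le3.102 .
$$

Consequently $(c_1c_2)^2\ge15/16$, so $(c_1c_2)^{-j}$ is at most $1.033$, $1.102$, $1.176$ for $j=1,3,5$. Also,

$$
0.5s_i\le1-c_i\le0.51s_i,\qquad 1.47s_i\le1-c_i^3\le1.5s_i .
$$

We differentiate $K$ and then substitute $2^{-1/2}\cos\theta=-k_1q_1$. On $\Gamma$ this gives

$$
\begin{gathered}
K_{11}=\frac{c_2-k_1s_1}{c_1^3},\qquad K_{12}=-\frac{q_1q_2}{c_1c_2},\qquad K_{111}=\frac{q_1\,(3c_2-k_1(1+2s_1))}{c_1^5},\qquad K_{112}=-\frac{q_2}{c_1^3c_2},\\
K_{1111}=\frac{(3+12s_1)c_2-k_1s_1(9+6s_1)}{c_1^7},\qquad K_{1112}=-\frac{3q_1q_2}{c_1^5c_2},\qquad K_{1122}=-\frac1{(c_1c_2)^3}.
\end{gathered}
$$

These formulas, and the bounds below, also hold with the indices exchanged.

*Second order.* Since $1-K_{11}=\big[(1-c_2)+k_1s_1-(1-c_1^3)\big]/c_1^3$,

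$$
1.32s_1+0.5s_2\le1-K_{11}\le1.8s_1+0.57s_2 .
$$

Thus $|K_{11}-K_{22}|\le1.3/16$, while $|2K_{12}|\le1.033/16$. Define $\nu_0=\frac14(K_{11}+K_{22})$ and $\mu=\frac14(K_{11}-K_{22}+2iK_{12})$. These $\pi$-periodic functions satisfy

$$
0.462\le\nu_0\le0.477,\qquad|\mu|\le0.027. \tag{7.3}
$$

*Third order.* We have $-0.18\le k_1(1+2s_1)-3c_2\le0.102+6.21s_1+1.53s_2\le0.5$. Hence

$$
|K_{111}|\le0.59|q_1|,\qquad|K_{122}|\le1.102|q_1|. \tag{7.4}
$$

*Fourth order.* The numerator of $K_{1111}$ is at least $3-1.53s_2-17.5s_1\ge1.9$, and $c_1^{-7}\ge1+3.5s_1$. So $K_{1111}\ge3-1.53s_2-10.85s_1$, and

$$
K_{1111}\ge2.3,\qquad|K_{1112}|\le0.111,\qquad|K_{1122}|\le1.102. \tag{7.5}
$$

### 7.3. The Linear Part

Let $\xi\in\mathbb C$ be the deviation of $q_1+iq_2$ from $\Gamma$. Then $\xi'=-i\,\partial_{\bar\xi}\mathcal K$, where

$$
\mathcal K=\nu_0|\xi|^2+\operatorname{Re}(\mu\bar\xi^2)+\mathcal K_3+\mathcal K_4+\cdots
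$$

and $\mathcal K_j$ is the Taylor term of $K$ of degree $j$.

We look for a $\pi$-periodic solution of $m'=-2i\nu_0m-i\mu-i\bar\mu m^2$. Such a solution is a fixed point of

$$
m\mapsto\frac{-i}{1-e^{-2i\int_0^\pi\nu_0}}\int_{\theta-\pi}^\theta e^{-2i\int_s^\theta\nu_0}\,(\mu+\bar\mu m^2)(s)\,ds .
$$

By (7.3), the denominator has modulus at least $2\sin(0.46\pi)>1.98$. Since $\pi\cdot0.027\cdot1.0025/1.98<0.05$, the map preserves the ball $\|m\|_\infty\le0.05$. It is a contraction there. Fix the resulting $m$.

For solutions of the linearized equation, differentiation gives

$$
(\xi-m\bar\xi)'=-i(\nu_0+m\bar\mu)(\xi-m\bar\xi).
$$

Make the area preserving substitution

$$
\xi=\frac{\zeta+m\bar\zeta}{\sqrt{1-|m|^2}}. \tag{7.6}
$$

The linearized equation for $\zeta$ is complex linear and area preserving. So it is a rotation, with Hamiltonian $(\nu_0+\operatorname{Re}(m\bar\mu))|\zeta|^2$. Multiplying $\zeta$ by a periodic phase replaces the coefficient by its mean $\nu$, and

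$$
0.46\le\nu\le0.48. \tag{7.7}
$$

The multipliers of $\Gamma$ are $e^{\pm2\pi i\nu}$, and $k\nu\notin\mathbb Z$ for $1\le k\le4$. These linear changes act on $\mathcal K_3$ and $\mathcal K_4$ by substitution. The phase affects none of the bounds that follow.

### 7.4. The Birkhoff Coefficient

Write $\mathcal K_3=2\operatorname{Re}(h_3\xi^3+h_1\xi^2\bar\xi)$, where

$$
h_3=\frac{(K_{111}-3K_{122})-i(3K_{112}-K_{222})}{48},\qquad h_1=\frac{(K_{111}+K_{122})-i(K_{112}+K_{222})}{16}.
$$

By (7.4) and $|q|\le\frac14$, we have $|h_3|\le0.0204$ and $|h_1|\le0.0266$. After (7.6), $\mathcal K_3=2\operatorname{Re}(g_3\zeta^3+g_1\zeta^2\bar\zeta)$. With $m_0=0.05$, expansion gives

$$
\begin{aligned}
|g_3|&\le1.004\big[(1+m_0^3)|h_3|+(m_0+m_0^2)|h_1|\big]\le0.022,\\
|g_1|&\le1.004\big[3(m_0+m_0^2)|h_3|+(1+2m_0+2m_0^2+m_0^3)|h_1|\big]\le0.033 .
\end{aligned} \tag{7.8}
$$

Let $g_0(\theta)$ be the mean of $\mathcal K_4$ over the circle $|\zeta|=1$. Let $L$ be the real matrix of (7.6), and let $\Sigma=LL^{\mathsf T}$. The eigenvalues of $\Sigma$ are $(1\pm|m|)/(1\mp|m|)$. Hence $\det\Sigma=1$, $|\Sigma_{12}|\le0.101$, and $\operatorname{tr}\Sigma\le2.011$. The fourth moments of the uniform measure on the circle give

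$$
\begin{aligned}
64g_0=\sum_{i,j,k,l}K_{ijkl}\Sigma_{ij}\Sigma_{kl}
={}&K_{1111}\Sigma_{11}^2+K_{2222}\Sigma_{22}^2+K_{1122}(2+6\Sigma_{12}^2)\\
&+4\Sigma_{12}(K_{1112}\Sigma_{11}+K_{1222}\Sigma_{22}).
\end{aligned}
$$

Since $\Sigma_{11}^2+\Sigma_{22}^2\ge2$, the bounds (7.5) yield $64g_0\ge4.6-2.28-0.1$. So $g_0\ge0.034$.

By (7.7), $|3\nu-j|\ge0.38$ and $|\nu-j|\ge0.46$ for every integer $j$. Formula (A.1), Parseval's identity, and (7.8) now give

$$
\tau_*\ge0.034-\frac{9\cdot0.022^2}{0.38}-\frac{3\cdot0.033^2}{0.46}>0.015 .
$$

This proves Proposition 7.1. ∎

## 8. Completion of the Proofs of Theorems 2.5 and 2.1

*Proof of Theorem 2.5.* After Propositions 6.2 and 7.1, only the statement about almost every parameter remains. The pair $(\alpha,\gamma)$ ranges over the triangle

$$
\mathcal S=\{0<\gamma\le\min(\alpha,1-\alpha)\}.
$$

The properties in Lemma 6.1 pass to uniform limits and determine $\Gamma$ uniquely. By the Arzelà–Ascoli theorem, $\Gamma$ depends continuously on $(\alpha,\gamma)\in\mathcal S$. By Lemma 6.3 and the implicit function theorem, the dependence is real analytic in the interior.

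Let $\lambda$ be the multiplier of $\mathcal Q$ with positive imaginary part. Use the corresponding left eigenvector with first entry $1$ as the complex coordinate. By Appendix A.2, the expression

$$
\mathcal D=(\lambda^6-1)(\lambda^8-1)\cdot(\lambda^3-1)\,\mathfrak b(\mathcal Q)
$$

defines a continuous function on $\mathcal S$ that is real analytic in the interior.

The map $\mathcal P=\mathcal Q^2$ has multiplier $\lambda^2$. Squaring the normal form gives $\mathfrak b(\mathcal P)=2\lambda\,\mathfrak b(\mathcal Q)$. Thus $\Gamma$ is a twist orbit exactly when $\mathcal D\ne0$. By Proposition 7.1, $\mathcal D(\frac12,\frac12)\neq0$. So $\mathcal D$ does not vanish identically on the connected interior of $\mathcal S$, and its zero set has measure zero. ∎

**Lemma 8.1 (Stability).** *Suppose that the orbit $\Gamma$ of (6.1) is a twist orbit. If $\tilde V$ is smooth, divergence free, and $C^4$-close to $V$, and if $p$ is close to $e_1$, then $\tilde V$ has a twist orbit calibrated in the direction $p$.*

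*Proof.* Since $1$ is not a multiplier, $\Gamma$ continues to an orbit $\tilde\Gamma$ of some period $\tilde T$. The twist conditions are open conditions on the $3$-jet of an area preserving map, so $\tilde\Gamma$ is a twist orbit.

Near $\Gamma$ use the coordinates $x$ and $w=(\sin y,\sin z)$, and write the streamline equation of $\tilde V$ as $w'=\mathbf f(x,w)$. Put

$$
\tilde\sigma=\frac{2\pi p_1}{\tilde T},\qquad h=\frac{p_2\tilde V_2+p_3\tilde V_3-\tilde\sigma}{\tilde V_1},\qquad \tilde\phi=p_2y+p_3z+l_0(x)+l(x)\cdot(\sin y,\sin z).
$$

Near $\Gamma$,

$$
\tilde V\cdot D\tilde\phi-\tilde\sigma=\tilde V_1\,(l_0'+l'\cdot w+l\cdot\mathbf f+h).
$$

This function and its $w$-gradient vanish on $\tilde\Gamma$ precisely when, along $\tilde\Gamma$,

$$
l'+(D_w\mathbf f)^{\mathsf T}l+D_wh=0,\qquad l_0'=-(l\cdot w)'-h .
$$

The homogeneous part of the first equation is the adjoint variational equation, which has no multiplier $1$. So there is a unique periodic solution $l$, and it depends continuously on $(\tilde V,p)$ in $C^1$. The integral of $h\,dx$ around $\tilde\Gamma$ is $-\tilde\sigma\tilde T=-2\pi p_1$. Hence $\tilde\phi-p\cdot X$ is periodic.

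For $(\tilde V,p)=(V,e_1)$, uniqueness shows that $\tilde\phi$ is the calibration $\phi$ of Proposition 6.2, up to a constant. Therefore $\tilde V\cdot D\tilde\phi$ is uniformly close to $V\cdot D\phi$, together with two derivatives in $(y,z)$. By (6.5), on each slice $\{x=\text{const}\}$ it is strictly concave in a fixed small disc around $\Gamma$, and less than $\tilde\sigma$ outside that disc. Its critical point on $\tilde\Gamma$ is thus its only maximum on the slice. ∎

*Proof of Theorem 2.1.* Let $\mathcal O$ be the set of all $(a,b,c)$ for which suitable $\mathcal N$ and $\mathcal C$ exist. This set is open, because $\mathcal N$ is also a neighborhood of nearby ABC fields. An orbit calibrated in the direction $p$ is calibrated for every positive multiple of $p$. So Theorem 2.5, Lemma 8.1, and Theorem 2.4 show that $\mathcal O$ contains $(1,1,1)$, with $e_1\in\mathcal C$, and almost every triple with $b\le\min\{a,c\}$. Cyclic permutation of the coordinates covers the other triples. ∎

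## 9. Consequences and Interpretation

### 9.1. Failure of the Small Scale Limit

*Proof of Corollary 2.2.* By uniqueness, $G^\varepsilon(X,t)=\varepsilon G(X/\varepsilon,t/\varepsilon)$. Suppose that $G^{\varepsilon_j}\to\bar G$ in $L^1_{\rm loc}$. By (2.1),

$$
\mathbf 1_{U_{\rm f}}(X/\varepsilon)\,\big(G^\varepsilon-p\cdot X+\sigma_{\rm f}At\big)\le C\varepsilon .
$$

The first factor converges weakly-$*$ in $L^\infty$ to a positive constant. Hence $\bar G\le p\cdot X-\sigma_{\rm f}At$ almost everywhere. The same argument on $U_{\rm s}$ gives $\bar G\ge p\cdot X-\sigma_{\rm s}At$ almost everywhere. This contradicts $\sigma_{\rm f}>\sigma_{\rm s}$. ∎

### 9.2. Vortex Tubes and KPP Fronts

*Proof of Corollary 2.6.* The tubes are given by Propositions 5.1 and 7.1 and cyclic symmetry. Write $V=V_{111}$. Zlatoš [Z] proved, for smooth periodic incompressible flows of mean zero, that

$$
\lim_{A\to\infty}\frac{c^*(p,A)}A=\sup\Big\{\frac{\int(V\cdot p)\,v^2}{\int v^2}:\ 0\neq v\in H^1(\mathbb T^3),\ V\cdot Dv=0,\ \|Dv\|_2^2\le f'(0)\|v\|_2^2\Big\}.
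$$

Apply Theorem A.2 to the Poincaré map of $\Gamma$, in a small neighborhood of the fixed point, with $s$ increasing outward. Define $w(h(\varphi,s))=|E\cap[s,1]|$. Extend $w$ by $|E|$ inside the annulus and by $0$ outside it. This function is Lipschitz. It is constant on each of the invariant curves and on each region between them, so it is invariant under the Poincaré map. Extension along streamlines gives a Lipschitz first integral $w\ge0$ on $\mathbb T^3$, nonzero and supported near $\Gamma$.

The coordinates $x_2,x_3$ are single valued near $\Gamma$, and $wV$ is divergence free. Hence $\int wV_2=\int wV_3=0$. Also $\int wV_1>0$, because $V_1>0$ near $\Gamma$. For small $|\eta|$, the function $v=1+\eta w$ is admissible, and

$$
\int(V\cdot p)\,v^2=2\eta p_1\int wV_1+O(\eta^2).
$$

If $p_1\ne0$, this is positive for a suitable $\eta$. If $p_1=0$, use a tube along another axis. ∎

### 9.3. What the Obstruction Shows

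*Chaos versus Communication.* The proof makes no use of what the streamlines outside the tube do, apart from an upper bound on their mean speed. However well they mix, they cannot draw the flame out of the fastest tube.

*Small Volume versus Fast Speed.* The tube $\mathcal T$ can be taken arbitrarily thin, at the price of a larger $A_0$ and a smaller gap $\sigma_{\rm f}-\sigma_{\rm s}$. So the slow set can fill all but an arbitrarily small fraction of the cell.

## 10. Conclusion and Further Questions

The curvature $G$-equation with its physical cutoff has no effective burning velocity at large intensity in the 1:1:1 ABC flow, in almost every ABC flow, and in all incompressible flows close to these. Our argument leaves out a closed null set of parameters, treats only a cone of directions, and gives no explicit threshold $A_0$. This suggests three questions.

**Q1.** What happens on the exceptional parameter set, in particular where the fastest orbit has a third order resonance?

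**Q2.** Does the effective burning velocity of $V_{111}$ fail to exist in every direction when $A$ is large?

**Q3.** For ABC flows, is the set of intensities at which it exists an interval, as it is for the shear flows of [MMTXY]?

## Appendix A. Background, Conventions, and Standard Tools

### A.1. Viscosity Solutions

Equation (1.1) is understood in the viscosity sense, with the semicontinuous envelopes of $B$ at $q=0$. It has a unique continuous solution, and $G-p\cdot X$ is periodic in $X$; see [CIL] and [GLXY, Section 2]. At $q=0$ we use only that the envelopes are nonnegative and locally bounded.

### A.2. The First Birkhoff Coefficient

Let a smooth planar map have a fixed point with multipliers $\lambda,\bar\lambda$, where $|\lambda|=1$ and $\lambda^k\ne1$ for $1\le k\le4$. Choose a linear complex coordinate in which its derivative is multiplication by $\lambda$. A polynomial change of variable tangent to the identity brings the map to the form

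$$
\zeta\mapsto\lambda\zeta+\mathfrak b\,\zeta^2\bar\zeta+O(|\zeta|^4).
$$

Whether $\mathfrak b$ vanishes does not depend on the coordinates. The product $(\lambda^3-1)\mathfrak b$ is a polynomial in $\lambda$, the Taylor coefficients of orders two and three, and their conjugates [K, Section 4.7]. If the map preserves a smooth area form, then $\mathfrak b=i\lambda\tau$ with $\tau$ real [SM].

Now let $\zeta'=-i\,\partial_{\bar\zeta}\mathcal K$, where $\mathcal K=\nu|\zeta|^2+\mathcal K_3+\mathcal K_4+\cdots$ is $2\pi$-periodic in $\theta$, and $k\nu\notin\mathbb Z$ for $1\le k\le4$. Write $\mathcal K_3=2\operatorname{Re}(g_3\zeta^3+g_1\zeta^2\bar\zeta)$ with $g_k=\sum_jg_{k,j}e^{ij\theta}$. Let $g_0(\theta)$ be the mean of $\mathcal K_4$ on $|\zeta|=1$. The normal form of $\mathcal K$ is $\nu|\zeta|^2+\tau_*|\zeta|^4+\cdots$, where

$$
\tau_*=\frac1{2\pi}\int_0^{2\pi}g_0\,d\theta-9\sum_j\frac{|g_{3,j}|^2}{3\nu-j}-3\sum_j\frac{|g_{1,j}|^2}{\nu-j}. \tag{A.1}
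$$

To see this, put $\zeta=\sqrt I\,e^{-i\varphi}$, so that $\varphi'=\partial_I\mathcal K$ and $I'=-\partial_\varphi\mathcal K$. The generating function $\chi$ with $(\partial_\theta+\nu\partial_\varphi)\chi=-\mathcal K_3$ removes the cubic term. It leaves the quartic term $\mathcal K_4+\partial_I\mathcal K_3\,\partial_\varphi\chi$, whose mean in $(\varphi,\theta)$ is $\tau_*I^2$ by Fourier expansion. A second change of variables removes the other quartic harmonics, which are nonresonant. The period map then has $\tau=-4\pi\tau_*$.

### A.3. Invariant Curves

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Theorem A.1 (Moser's Small Twist Theorem [Mo]; see also [SM, §§32–34]).** *For every $\epsilon>0$ there are $l\in\mathbb N$ and $\delta>0$ with the following property. Let $\omega\in\mathbb R$ and $0<|\varrho|\le1$, and let*

$$
(\varphi,R)\mapsto\big(\varphi+\omega+\varrho(R+f_1(\varphi,R)),\ R+\varrho f_2(\varphi,R)\big)
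$$

*be a smooth embedding of $\mathbb T\times[1,2]$ under which every noncontractible simple closed curve meets its image. If $\|f_1\|_{C^l}+\|f_2\|_{C^l}<\delta$, then there is an invariant $C^2$ graph $R=\psi(\varphi)$ with $\|\psi-R_0\|_{C^2}<\epsilon$ for some constant $R_0\in[1,2]$.*

The next result is used only for the KPP statement in Corollary 2.6.

**Theorem A.2 (Smooth Families of KAM Curves [L, P]).** *Let a smooth area preserving map have a fixed point satisfying the conditions in Definition 2.3(2). In every neighborhood of that point there are a $C^1$ embedding $h$ of $\mathbb T\times[0,1]$, encircling the point, and a compact set $E\subset[0,1]$ of positive measure, such that $h(\mathbb T\times\{s\})$ is invariant for every $s\in E$.*
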